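\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\supp}{supp}

\title{The Cohomological Excess of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harer showed that the cohomology of the moduli space $\M_g$ stops in degree $4g-5$, and Diaz that its complete subvarieties have dimension at most $g-2$. Looijenga's conjecture on affine covers predicts a common generalisation: a constructible sheaf on $\M_g$ has no cohomology above the dimension of its support plus $g-2$. This prediction is proven here in every genus, with rational coefficients, together with its analogues for pointed and for stable curves. The bound is sharp. The proof applies Morse theory to an electrical resistance, on subsets of moduli space cut out by length functions.

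\medskip
\noindent\textit{Key words:} moduli space; constructible sheaf; stratified Morse theory; length function; cohomological dimension

\noindent\textit{Mathematics Subject Classification:} 14H10; 32G15; 32S60; 57K20
\end{abstract}

\section{Introduction}

The moduli space $\M_g$ of closed Riemann surfaces of genus $g\geq 2$ is the quotient of Teichm\"uller space by the mapping class group. It is an orbifold of complex dimension $3g-3$. By a theorem of Harer \cite{Harer}, its finite covers have no rational cohomology above degree
\[
4g-5=(3g-3)+(g-2).
\]
One would like to account for this number by Morse theory on Teichm\"uller space. This has been pursued through the Thurston spine \cite{Thurston} and its relation to the handles of the systole function \cite{Irmer}. The Thurston spine is however too large for the purpose: in some genera its dimension is at least $(5-\epsilon)g$ \cite{FB}.

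The number $g-2$ also appears in the theorem of Diaz \cite{Diaz}, as a bound on the dimension of a complete subvariety of $\M_g$. Looijenga explained the coincidence by the conjecture that $\M_g$ is a union of $g-1$ affine open sets; see \cite{HL,RV}. By Artin's vanishing theorem, this would bound the cohomology of every constructible sheaf. That bound is proven here unconditionally. Throughout, $\M_{g,n}$ is the moduli space of surfaces with $n$ marked points.

\begin{Theorem}\label{main}
Let $\mathcal F$ be an algebraically constructible sheaf of $\Q$-vector spaces on $\M_{g,n}$, where $g\geq1$ and $2g-2+n>0$. Then $H^k(\M_{g,n},\mathcal F)=0$ whenever
\[
k>\dim\supp\mathcal F+\begin{cases} g-2&\text{if } n=0,\\ g-1&\text{if } n\geq1.\end{cases}
\]
These bounds are sharp.
\end{Theorem}

Informally, moduli space is exactly $g-2$ steps away from being affine, and no subvariety of it is further away than that.

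\begin{Corollary}\label{sub}
A closed subvariety of $\M_g$ of dimension $d$ has no cohomology above degree $d+g-2$, with coefficients in any rational local system of finite rank.
\end{Corollary}

When the subvariety is $\M_g$ itself, this is Harer's bound for such coefficients. When it is complete, its fundamental class gives $2d\leq d+g-2$, which is the theorem of Diaz. The next result extends the bound over part of the Deligne--Mumford compactification.

\begin{Theorem}\label{stable}
Let $U\subset\Mb_{g,n}$ be the open set of stable curves with at most $m$ irreducible components of geometric genus zero. For every algebraically constructible sheaf $\mathcal F$ of $\Q$-vector spaces on $U$, the group $H^k(U,\mathcal F)$ vanishes when $k>\dim\supp\mathcal F+g-1+m$.
\end{Theorem}

For local systems on $U$, this bound is due to Mondello \cite{Mondello08}.

The affine cover has been constructed for $g\leq5$ by Fontanari and Pascolutti \cite{FP}, and it gives Theorem~\ref{main} for $\M_g$ in those genera. A proof in all genera was announced by Looijenga \cite{Looijenga}. To the author's knowledge that preprint was withdrawn, and the statement has remained open. For the analytic counterpart, the Dolbeault cohomological dimension, Mondello \cite{Mondello17} obtained the bound $2g-2$, where $g-2$ is expected. Neither the existence of the affine cover nor the expected bound for coherent sheaves is proven here.

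The Morse function used below is the resistance met by a current that flows through the surface from a marked point $z$ to a variable point $p$. Its Levi form has at most $g$ nonpositive eigenvalues. Integrating over $p$ lowers this count to $g-1$, and forgetting $z$ lowers it to $g-2$. The difficulty is that resistance is not a proper function, since a part of the surface far from $z$ and $p$ can degenerate unnoticed. Such a part is treated by moving $p$ into it, and by correcting the resistance so that only the genus of that part is counted. The resulting estimate improves on itself by one, and this closes the argument.

Several ideas are borrowed. The rank bound behind the Levi form is that of the foliation by real-normalised differentials, which Grushevsky and Krichever \cite{GK} used to reprove the theorem of Diaz. Its relation to the cotangent classes appears in the work of Hain \cite{Hain}. Collapsing the components without marked points goes back to Kontsevich \cite{Kontsevich} and Keel \cite{Keel}. Levi forms of geometric functions were applied to this problem in \cite{Mondello17}. No statement about the Thurston spine is assumed.

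\medskip
\textbf{Organisation of the paper.} Section~\ref{defns} collects the background and a Morse lemma for constructible complexes. Section~\ref{key} constructs the two functions to which that lemma is applied. Section~\ref{local} proves a bound along the boundary of moduli space, and Section~\ref{global} deduces the theorems above from it. Sharpness and some examples are discussed in Section~\ref{examples}.

\section{Definitions and conventions}\label{defns}

Moduli spaces are regarded as complex orbifolds, and sheaves are sheaves of $\Q$-vector spaces. Cohomology is therefore a direct summand of the cohomology of any finite \'etale cover. The Levi form of a real function $\Phi$ is written $\Lv\Phi$.

\medskip
\textbf{Amplitude.} A \textit{complex} means a bounded complex of sheaves with constructible cohomology. On an algebraic orbifold, constructibility is meant in the algebraic sense. Set
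\[
\amp G=\max_k\bigl(k+\dim\supp\mathcal H^k(G)\bigr).
\]
Thus $\amp G\leq\rho$ says that $G$ lies in perverse degrees at most $\rho$. The \textit{cohomological excess} of an algebraic orbifold $M$ is the least $c$ such that $H^k(M,G)=0$ for all complexes $G$ and all $k>\amp G+c$. Pulling back along a smooth family of curves raises amplitude by one. The following facts are in \cite[Section 4.1]{BBD}.
\begin{itemize}
\item[(A1)] Direct image under an affine morphism does not increase amplitude. In particular, affine varieties have excess zero.
\item[(A2)] If $H^k(U,G)=0$ for all $k>\rho$ and all affine $U$ \'etale over $M$, then $\amp G\leq\rho$.
\item[(A3)] If $i$ is the inclusion of a locally closed subset locally defined by $c$ equations, then $\amp i^!G\leq\amp G+c$.
\end{itemize}

\textbf{Test tori.} In local coordinates $x_i$ on a complex manifold, consider
\[
\varphi=\sum_{i\leq d}\bigl(|x_i|^2-\epsilon^2\bigr)^2+\sum_{i>d}|x_i|^2 .
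\]
Its zero set $K$ will be called a \textit{test torus}. Near $K$ the function $\varphi$ is strictly plurisubharmonic.

For every nonzero complex $G$ there is a test torus with $H^{\amp G}(K,G)\neq0$. Indeed, let $k+d=\amp G$, where $d=\dim\supp\mathcal H^k(G)$. Centre the coordinates at a general point of a $d$-dimensional component of this support, with $x_1,\dots,x_d$ running along it. Then $G|_K$ is a sum of shifted constant sheaves, one of which lies in degree $k$.

\medskip
\textbf{Length functions.} Tangent vectors to Teichm\"uller space at a hyperbolic surface $X$ of finite area are harmonic Beltrami differentials $\mu$. Let $c$ be a closed geodesic with length function $\ell_c$. Denote by $W_c>0$ the bounded solution of $(2-\Delta)W_c=\delta_c$, where $\delta_c$ is arclength measure on $c$. The first derivative $\partial\ell_c(\mu)$ is the integral along $c$ of a component of $\mu$. Wolf's formula for the Hessian \cite{Wolf} gives
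\begin{equation}\label{wolf}
\Lv\ell_c(\mu)=A\int_X|\mu|^2W_c\,dA+B(\mu|_c).
\end{equation}
Here $A>0$ is a constant, and $B\geq0$ is an explicit double integral along $c$, continuous in $\ell_c$ and in the restriction $\mu|_c$. Wolpert \cite{Wolpert08} proved that $\ell_c\,\Lv\ell_c\geq2|\partial\ell_c|^2$. Consequently
\begin{equation}\label{root}
\Lv\sqrt{\ell_c}\,(\mu)\geq\tfrac38A\,\ell_c^{-1/2}\int_X|\mu|^2W_c\,dA .
\end{equation}

\textbf{Cusp coordinates.} At a puncture $z$, the hyperbolic metric determines a local coordinate $w_z=e^{2\pi i\zeta}$ up to rotation, where $\zeta$ ranges over the upper half plane. Requiring $\partial/\partial w_z$ to have length one defines a norm on the tangent line at $z$. Let $\omega_z=\Lv\log\|v\|$, where $v$ is a local holomorphic frame of this line bundle. By \cite{Wolpert07}, the norm extends continuously over the Deligne--Mumford compactification, and $\omega_z$ is a positive multiple of the Takhtajan--Zograf form of $z$. In particular, $\omega_z$ is positive definite on the open moduli space.

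\begin{Lemma}\label{pole}
On a moduli space of smooth curves with a marked point $z$, there is a real-analytic function $u\leq0$ that tends to $-\infty$ at infinity and satisfies $\Lv u\geq-\omega_z$.
\end{Lemma}

\begin{proof}
The cotangent line bundle $\psi_z$ on the compactification has a continuous semipositive metric, whose curvature is positive on the interior. Hence $\psi_z$ is nef, and it is big on every subvariety that meets the interior. The augmented base locus of a nef line bundle is the union of the subvarieties on which it is not big \cite{Nakamaye,Birkar}. For some $m$, the boundary is therefore the common zero set of finitely many sections $s_i$ of $\psi_z^m$. Take $u=\frac1{2m}\log\sum\|s_i\|^2$, minus a constant.
\end{proof}

\textbf{Main pieces.} Fix a surface $S$ of genus $g$ with $n\geq1$ marked points, and call the first of them $z$. A \textit{main piece} $Y$ is a component of the complement of a multicurve that contains all the marked points. The case $Y=S$ is allowed. The curves adjacent to $Y$ are its \textit{necks}. The genus of $Y$ is written $g(Y)$, and
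\[
r(Y)=g-g(Y).
\]
Let $\T_Y$ and $\M_Y$ be the Teichm\"uller and moduli spaces of $Y$, with its ends regarded as labelled punctures. Let $\Mb_{Y^c}$ be the product of the compactified moduli spaces of the other components of the complement of the necks. Pinching the necks defines a map
\[
\iota_Y\colon\M_Y\times\Mb_{Y^c}\longrightarrow\Mb_{g,n}.
\]

\begin{Definition}[boundary complex]
For a complex $P$ on $\M_{g,n}$, let $\overline P=Rj_*P$, where $j$ is the inclusion into $\Mb_{g,n}$. The \textit{boundary complex} of $P$ along $Y$ is the complex
\[
\Psi_Y(P)=R\,\mathrm{pr}_{1*}\,\iota_Y^*\overline P
\]
on $\M_Y$. In particular, $\Psi_S(P)=P$.
\end{Definition}

\textbf{The cover associated with a main piece.} Let $H$ be the group of mapping classes supported in a thin neighbourhood of $S\setminus Y$. Consider the points of augmented Teichm\"uller space at which every pinched curve is a neck or lies outside $Y$. Their quotient by $H$ is a complex orbifold $\N_Y$. It is \'etale over $\Mb_{g,n}$, because $H$ contains the Dehn twists about all these curves; see \cite{HK}. The pullback of $\overline P$ to $\N_Y$ is again written $\overline P$. The locus where all the necks are pinched is $\T_Y\times\Mb_{Y^c}$.

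The marked points of a curve $X\in\N_Y$ lie on a single irreducible component. The normalisation of this component is the \textit{main component} of $X$, and it corresponds to a main piece $Y'\supset Y$. The finitely many $H$-orbits of such $Y'$ divide $\N_Y$ into locally closed \textit{strata}. Since $H$ contains all mapping classes supported outside $Y'$, the stratum of $Y'$ has a finite \'etale cover
\begin{equation}\label{stratum}
B_{Y'}\times\Mb_{Y'^c},
\end{equation}
where $B_{Y'}$ is a manifold covering $\M_{Y'}$. The direct image of $\overline P$ on $B_{Y'}$ is the pullback of $\Psi_{Y'}(P)$.

\subsection{A Morse lemma}

The following is a standard consequence of stratified Morse theory \cite{GM,Schurmann}. The proof is included because of the boundary conditions.

\begin{Lemma}\label{morse}
Let $G$ be a complex on a complex manifold $N$, and let $\Phi_0,\Phi_1,\Phi_2$ be real-analytic functions for which $\{\Phi_0\geq0,\ \Phi_1\leq0,\ \Phi_2\leq0\}$ is compact. Suppose that every tangent space of $N$ has a complex subspace of codimension at most $q$ on which $\Lv\Phi_0$ is positive definite and $\Lv\Phi_1$, $\Lv\Phi_2$ are nonnegative. Then
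\[
H^k_c\bigl(\{\Phi_0>0,\ \Phi_1\leq0,\ \Phi_2\leq0\},G\bigr)=0\qquad\text{for }k>\amp G+q.
\]
\end{Lemma}

\begin{proof}
Replace $N$ by a relatively compact neighbourhood of the compact set, and choose a complex Whitney stratification adapted to $G$. The group in question is an iterated direct limit of the groups defined by $\Phi_0>\epsilon_0$ and $\Phi_i\leq\epsilon_i$, as the $\epsilon$'s decrease to zero. By Sard's theorem, it can therefore be assumed that the three hypersurfaces are transverse to the strata and to one another. After a $C^2$-small perturbation, $\Phi_0$ is a stratified Morse function on $\{\Phi_1\leq0,\ \Phi_2\leq0\}$.

Consider a critical point lying on a complex stratum $Z$ of dimension $d$. At this point some combination $\Phi=\Phi_0+\lambda_1\Phi_1+\lambda_2\Phi_2$ is stationary on $Z$, with $\lambda_i=0$ unless $\Phi_i=0$. If some $\lambda_i$ is negative, then $\Phi_0$ decreases from the corresponding wall into the domain, and the local Morse group vanishes.

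Otherwise the local Morse group is the normal Morse group of $G$ along $Z$, shifted by the tangential index. The normal Morse group lies in degrees at most $\amp G-d$. The tangential index is at most the index of the real Hessian of $\Phi|_Z$. As $\Lv\Phi$ is positive on a complex subspace of $TZ$ of dimension at least $d-q$, that index is at most $d+q$. Every local Morse group thus lies in degrees at most $\amp G+q$.
\end{proof}

\section{Tubes and resistance}\label{key}

In this section a main piece $Y\neq S$ and a test torus $K\subset\T_Y$ are fixed. The first lemma surrounds $K\times\Mb_{Y^c}$ by pseudoconvex neighbourhoods, called \textit{tubes}. The second provides a Morse function on the universal curve over a tube.

\subsection{Tubes}

\begin{Lemma}\label{tube}
There are a continuous function $\widehat\varphi\geq0$ on $\N_Y$ and a number $\delta_0>0$ with the following properties.
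\begin{enumerate}
\item[(1)] The tubes $V_\delta=\{\widehat\varphi\leq\delta\}$, for $0<\delta\leq\delta_0$, are compact. Their intersection is $K\times\Mb_{Y^c}$.
\item[(2)] The function $\widehat\varphi$ depends only on the main component. On each $B_{Y'}$ it is real-analytic and plurisubharmonic where $\widehat\varphi<\delta_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose simple closed curves $c_1,\dots,c_N$ that fill $Y$ and whose lengths give a real-analytic embedding $\ell\colon\T_Y\to\R^N$. Choose a continuous function $F\geq0$ on $\R^N$ that vanishes exactly on $\ell(K)$, is at least $1$ outside a compact set, is real-analytic near $\ell(K)$, and satisfies $F\circ\ell=\varphi$ near $K$. Define
\[
\widehat\varphi=F(\ell_{c_1},\dots,\ell_{c_N})+\sum_e\sqrt{\ell_e},
\]
where $e$ runs over the necks. If $\T_Y$ is a point, the first term is omitted.

On $V_\delta$ with $\delta<1$, the necks and the $c_i$ have bounded length. By Bers' theorem \cite{Buser}, each of these surfaces has a pants decomposition of bounded length that contains the necks, and there are finitely many such decompositions up to $H$. This gives (1).

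In (2), only plurisubharmonicity needs proof. A continuous function that is plurisubharmonic off a divisor is plurisubharmonic everywhere, so it is enough to consider smooth curves. If $\T_Y$ is a point, \eqref{root} suffices.

Otherwise, suppose that there are smooth curves $X_j$ with $\widehat\varphi(X_j)\to0$, and tangent vectors $\mu_j$ with $\Lv\widehat\varphi(\mu_j)<0$. After passing to a subsequence, the subsurfaces $Y_j\subset X_j$ bounded by the necks converge to a cusped surface $Y_\infty\in K$. Put $W=\sum W_{c_i}$ and
\[
m_j=\int_{X_j}|\mu_j|^2W\,dA,\qquad n_j=\sum_e\ell_e^{-1/2}\int_{X_j}|\mu_j|^2W_e\,dA .
\]
Scale $\mu_j$ so that $m_j+n_j=1$. The functions $W$ are uniformly bounded, and converge locally uniformly to the corresponding positive function on $Y_\infty$. The mean value inequality then allows the assumption that $\mu_j$ converges locally uniformly to a harmonic Beltrami differential $\mu_\infty$ on $Y_\infty$.

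It will now be shown that no part of $m_j$ is lost in the limit. Within distance one of a neck $e$, the function $W_e$ is bounded below by a universal positive constant. Hence the integral of $|\mu_j|^2$ over these unit neighbourhoods tends to zero. On $X_j\setminus Y_j$, the maximum principle gives $W\leq C\sum_eW_e$. The contribution of $X_j\setminus Y_j$ to $m_j$ therefore also tends to zero.

The half-collars in $Y_j$ remain. Expand $\mu_j$ in Fourier modes there; these are orthogonal on every concentric subannulus. Let $t$ be the flat coordinate running from the neck $e$ towards the thick part. The $k$-th mode contributes to $|\mu_j|^2dA$ a density proportional to
\[
e^{2kt}\cos^2(\ell_et/2\pi)\,dt .
\]
For $k\leq0$ this decreases with $t$, and the unit neighbourhood of $e$ takes up a definite fraction of the range of $t$. The total contribution of these modes therefore tends to zero. For $k\geq1$ the density decays exponentially with the flat distance from the thick part, uniformly in $j$ and $k$. The cusps at the marked points carry only modes of this second kind.

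It follows that $\mu_\infty$ is square integrable, so that it is a tangent vector to $\T_Y$. It also follows that $\int|\mu_j|^2W_{c_i}\,dA$ converges to the corresponding integral on $Y_\infty$, for each $i$. Write $m_\infty=\lim m_j$. By \eqref{wolf} and the chain rule, the Levi form of $F(\ell_{c_1},\dots,\ell_{c_N})$ evaluated on $\mu_j$ tends to $\Lv\varphi(\mu_\infty)$. Together with \eqref{root}, this gives
\[
\liminf\Lv\widehat\varphi(\mu_j)\geq\Lv\varphi(\mu_\infty)+\tfrac38A\,(1-m_\infty).
\]
The first term on the right is positive if $\mu_\infty\neq0$. If $\mu_\infty=0$ then $m_\infty=0$, and the second term is positive. Both cases contradict the choice of $\mu_j$.
\end{proof}

\subsection{The resistance function}

Decrease $\delta_0$ so that all the necks have length less than $1/2$ on $V_{\delta_0}$. Let $\pi$ be the projection of the universal stable curve over $V_{\delta_0}$. Denote by $D$ the open set of pairs $(X,p)$ for which $p$ is a smooth point of $X$ lying on the main component. Over smooth curves, $D$ contains the whole fibre. The map $\pi|_D$ is smooth, so $\pi^*\overline P$ on $D$ is the direct image of its restriction to the part of $D$ lying over smooth curves.

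The collar or cusp of each neck contains an equidistant curve or horocycle of length one, on each side that faces $Y$. These curves bound a subsurface of $X$ isotopic to $Y$, called the \textit{core}. The marked points are counted as part of it, and the union of the cores is a compact subset of $D$. Let $O$ be the closure of the complement of the cores in the universal curve.

Fix disjoint simple closed curves $a_1,\dots,a_{g(Y)}$ in $Y$ whose union does not separate $Y$. By the collar lemma, their geodesic representatives lie in the interior of the core.

Take $(X,p)\in O\cap D$, and let $\widehat X$ be the main component, regarded as a closed Riemann surface. Puncture it at $p$, at the marked points and at the preimages of the nodes, and let $w_z,w_p$ be the resulting cusp coordinates. There is a unique harmonic function $h$ on $\widehat X\setminus\{z,p\}$, and a unique number $R$, such that
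\[
h=\log|w_z|+o(1)\ \text{ at }z,\qquad h=-\log|w_p|+R+o(1)\ \text{ at }p .
\]
The number $R$ is the reduced resistance between $z$ and $p$. Let $\beta$ be the vector of fluxes $\beta_i=\frac1{2\pi}\int_{a_i}*dh$. Let $\Gamma$ be the Gram matrix of the classes $a_i$ for the Hodge inner product on $H_1(\widehat X,\R)$.

\begin{Definition}[resistance function]
The \textit{resistance function} relative to $Y$ is
\[
f=R+2\pi\,\beta^{t}\,\Gamma^{-1}\beta\colon\ O\cap D\longrightarrow\R .
\]
\end{Definition}

This function depends only on the pointed main component and on $p$. Its second term removes the handles of $Y$ from the Levi form. Let $C_{Y'}\to B_{Y'}$ be the universal curve, punctured at the marked points and nodes. It is a covering space of the moduli space of $Y'$ with one extra puncture $p$, and so it carries the forms $\omega_z$ and $\omega_p$.

\begin{Lemma}\label{res}
The function $f$ is continuous, and its sublevel sets are compact. On the open subset of $C_{Y'}$ given by the interior of $O$, it is real-analytic, and every tangent space has a complex subspace of codimension at most $g(Y')-g(Y)$ on which
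\[
\Lv f=\omega_z+\omega_p .
\]
\end{Lemma}

\begin{proof}
Suppose that $(X_j,p_j)\to(X,p)$ in $O\cap D$. The cusp coordinates converge. Subtract cut-off logarithms at $z$ and $p_j$ from the harmonic functions $h_j$. The remainders have bounded Dirichlet energy, by the Poincar\'e inequality on a fixed connected subsurface containing both poles. The harmonic forms dual to $a_i$ also have bounded energy, by comparison with closed forms supported near $a_i$.

Any limit of these functions or forms is harmonic with finite energy near the preimages of the nodes, and so extends across them. It has the prescribed poles or periods, and is therefore the corresponding object on $\widehat X$. Hence $R$, $\beta$ and $\Gamma$ converge, and $f$ is continuous.

The discs $|w_z|<e^{-2\pi}$ and $|w_p|<e^{-2\pi}$ are embedded and disjoint. If $\lambda$ is the extremal distance between them, then $f\geq R\geq2\pi\lambda-4\pi$. Suppose that $(X_j,p_j)$ converges to a point of $O\setminus D$. In the limiting $(n+1)$-pointed stable curve, $p$ and $z$ lie on different components. For large $j$ the two discs are therefore separated by a union of boundedly many collars, whose moduli tend to infinity. Thus $\lambda\to\infty$. As $O$ is compact, so are the sublevel sets of $f$.

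To compute the Levi form, extend the $a_i$ to the $a$-cycles of a symplectic basis of $H_1(\widehat X)$. Let $\tau$ be the period matrix and $I=\operatorname{Im}\tau$. Let $v$ be the vector of normalised abelian integrals from $z$ to $p$, along a path that avoids $a_1,\dots,a_{g(Y)}$, and put $y=\operatorname{Im}v$. Write $E$ for the prime form \cite{Fay}, expressed in local coordinates $\zeta_z,\zeta_p$ that vary holomorphically with the pointed curve. The expression $|E|\exp(-\pi y^tI^{-1}y)$ is single valued, and $h$ is a difference of two of its logarithms, up to a constant. This gives
\[
R=2\log|E(z,p)|-2\pi\,y^tI^{-1}y+\log\|\partial/\partial\zeta_z\|+\log\|\partial/\partial\zeta_p\| .
\]

Use the subscript $1$ for the first $g(Y)$ indices, and $2$ for the remaining $g(Y')-g(Y)$. The bilinear relations give $\beta=\pm(I^{-1}y)_1$ and $\Gamma=(I^{-1})_{11}$. By the Schur complement formula,
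\[
y^tI^{-1}y=y_2^tI_{22}^{-1}y_2+\beta^t\Gamma^{-1}\beta .
\]
Therefore
\[
f=2\log|E(z,p)|-2\pi\,y_2^tI_{22}^{-1}y_2+\log\|\partial/\partial\zeta_z\|+\log\|\partial/\partial\zeta_p\| .
\]
The first term is pluriharmonic, and the last two have Levi forms $\omega_z$ and $\omega_p$. Both $v_2$ and $\tau_{22}$ are holomorphic, and differentiation shows that
\[
\Lv\bigl(y_2^tI_{22}^{-1}y_2\bigr)=\tfrac12\,\theta^tI_{22}^{-1}\overline\theta,\qquad\text{where}\quad\theta=dv_2-d\tau_{22}\,I_{22}^{-1}y_2 .
\]
The vector $\theta$ consists of $g(Y')-g(Y)$ forms of type $(1,0)$. Their common kernel is the required subspace.
\end{proof}

\section{Proof of the bound on boundary complexes}\label{local}

The next theorem is the main step. It measures the failure of moduli space to be affine near the curves with a given main component, in terms of the genus that this component has lost.

\begin{Theorem}\label{localthm}
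Let $n\geq1$, and let $P$ be a complex on $\M_{g,n}$ with $\amp P\leq0$. For every main piece $Y\neq S$,
\[
\amp\Psi_Y(P)\leq r(Y)-1 .
\]
\end{Theorem}

\begin{proof}
There are finitely many main pieces up to the mapping class group. Let $\kappa\geq0$ be the least nonnegative integer such that
\begin{equation}\label{kappa}
\amp\Psi_{Y'}(P)\leq r(Y')+\kappa\qquad\text{for all main pieces }Y'.
\end{equation}
It will be shown that
\begin{equation}\label{better}
\amp\Psi_Y(P)\leq r(Y)+\kappa-1\qquad\text{for all }Y\neq S .
\end{equation}
Since $\amp\Psi_S(P)\leq0=r(S)$, the minimality of $\kappa$ then forces $\kappa=0$, and \eqref{better} becomes the theorem.

Fix $Y\neq S$ and a test torus $K\subset\T_Y$, and write $r=r(Y)$. To prove \eqref{better}, it suffices to show that $H^k(K,\Psi_Y(P))=0$ for $k\geq r+\kappa$. The notation of Section~\ref{key} will be used.

The frontier of $O$ is a compact subset of $D$. Choose a number $T$ larger than the maximum of $f$ on it. For $\delta<\delta_0$ and $b\geq T$, let $D_\delta$ be the part of $D$ over $V_\delta$, and put
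\[
E_b=D_\delta\setminus\{x\in O\cap D\mid f(x)>b\}.
\]
By Lemma~\ref{res}, the sets $E_b$ are compact and exhaust $D_\delta$.

\begin{Claim}
If $T\leq a<b$ and $i>r+\kappa+1$, then $H^i(E_b,E_a;\pi^*\overline P)=0$.
\end{Claim}

This group is the compactly supported cohomology of
\[
\Omega=\{x\in O\cap D\mid a<f\leq b,\ \widehat\varphi\leq\delta\}.
\]
By the long exact sequences for compact supports, it is enough to prove the vanishing over each stratum of $\N_Y$. Pass to the finite cover \eqref{stratum} of the stratum of $Y'$. The conditions defining $\Omega$ do not involve the compact factor $\Mb_{Y'^c}$. By proper base change, the group to be considered is
\[
H^i_c\bigl(\Omega',\pi^*\Psi_{Y'}(P)\bigr),
\]
where $\Omega'\subset C_{Y'}$ is defined by the same conditions as $\Omega$.

Pull the function $u$ of Lemma~\ref{pole} back to $C_{Y'}$. As $t\in(0,1)$ decreases to zero, $\Omega'$ is the increasing union of its open subsets
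\[
\Omega'_t=\{f+tu>a,\ f\leq b,\ \widehat\varphi\leq\delta\}.
\]
Its compactly supported cohomology is the direct limit of theirs.

If $>$ is replaced by $\geq$ in the definition of $\Omega'_t$, the result is a compact subset of $C_{Y'}$ in the interior of $O$. Indeed, $f\geq T$ on it, which keeps it away from the frontier of $O$. A sequence in it subconverges in $E_b$. A limit in another stratum would have a more degenerate main component, and this is excluded because $u$ is bounded below on the set.

On the subspace given by Lemma~\ref{res},
\[
\Lv(f+tu)\geq(1-t)\omega_z+\omega_p>0,\qquad\Lv f>0,\qquad\Lv\widehat\varphi\geq0 .
\]
Lemma~\ref{morse} therefore applies, with $q=g(Y')-g(Y)$. By \eqref{kappa}, the complex $\pi^*\Psi_{Y'}(P)$ has amplitude at most $r(Y')+\kappa+1$. Since $q+r(Y')=r$, the cohomology of $\Omega'_t$ with compact supports vanishes above degree $r+\kappa+1$. This proves the claim.

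Fix $i>r+\kappa+1$. By the claim, the groups $H^i(E_b,E_T;\pi^*\overline P)$ vanish, and the groups $H^{i-1}(E_b,E_T;\pi^*\overline P)$ form an inverse system with surjective maps. The Milnor sequence gives
\begin{equation}\label{vanish}
H^i(D_\delta,E_T;\pi^*\overline P)=0\qquad\text{for }i>r+\kappa+1 .
\end{equation}

It remains to descend from the universal curve to the tube. Choose an arc in $Y$ from $z$ to a neck $e$. For a smooth curve $X$, straighten this arc to the geodesic ray from the cusp $z$ that meets $e$ at a right angle, and let $s(X)$ be its foot. The arc is preserved by $H$, so $s$ is a continuous section of $\pi$ over the smooth curves in $V_{\delta_0}$. It takes values in $O$. As $\widehat\varphi(X)\to0$ the neck shrinks to a node, so $s(X)$ leaves every compact subset of $D$. By Lemma~\ref{res}, $f(s(X))\to\infty$.

Now let $k\geq r+\kappa$, and let
\[
\xi\in H^k\bigl(K,\Psi_Y(P)\bigr)=H^k\bigl(K\times\Mb_{Y^c},\overline P\bigr).
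\]
By Lemma~\ref{tube}, $\xi$ extends to the open tube $V'=\{\widehat\varphi<\delta_1\}$ for some $\delta_1<\delta_0$. Decrease $\delta_1$ so that $f\circ s>T+1$ on the smooth curves in $V'$. A class of $\overline P$ on $V'$ is the same as a class of $P$ on the set of smooth curves in $V'$. Over that set, $\pi$ is a bundle of closed oriented surfaces, and $s$ has a Gysin map. This yields a class
\[
s_*\xi\in H^{k+2}\bigl(D|_{V'},\pi^*\overline P\bigr)
\]
whose integral over the fibre is $\xi$.

Fix $\delta<\delta_1$. The complement of $\{x\in O\cap D\mid f\geq T+1\}$ in $D|_{V'}$ is an open set that contains $E_T$ and misses the image of $s$. Hence $s_*\xi$ restricts to zero on $E_T$. Its restriction to $D_\delta$ therefore comes from $H^{k+2}(D_\delta,E_T;\pi^*\overline P)$, which vanishes by \eqref{vanish}. Integrating over the fibre shows that the extension of $\xi$ is zero on $\{\widehat\varphi<\delta\}$. Thus $\xi=0$, and \eqref{better} follows.
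\end{proof}

\begin{Remark}
The stratum with $Y'=Y$ occurs in the claim, so the argument uses a bound on the very complex being estimated. This is harmless, because integration over the fibre gains one degree. It is the reason for introducing $\kappa$ instead of arguing by induction.
\end{Remark}

\section{The excess of moduli space}\label{global}

\begin{proof}[Proof of the vanishing in Theorem~\ref{main}]
Suppose first that $n=1$. Let $P$ be a complex on $\M_{g,1}$ with $\amp P\leq0$, and let $k$ be the largest degree in which it has cohomology. Let $P'$ be the pullback of $P[1]$ to $\M_{g,2}$, so that $\amp P'\leq0$.

On the surface with two marked points, take $Y$ to be a disc containing both. Then $\M_Y$ is a point and $r(Y)=g$. The map $\iota_Y$ is the tautological section of $\Mb_{g,2}\to\Mb_{g,1}$, along which this projection is smooth. The cohomology of a punctured disc gives the Gysin triangle
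\[
\overline P[1]\longrightarrow\iota_Y^*\overline{P'}\longrightarrow\overline P\longrightarrow\overline P[2],
\]
and with it the exact sequence
\[
H^k\bigl(\Psi_Y(P')\bigr)\longrightarrow H^k(\M_{g,1},P)\longrightarrow H^{k+2}(\M_{g,1},P)=0 .
\]
Hence $\Psi_Y(P')$ has cohomology in degree $k$. Theorem~\ref{localthm} shows that $k\leq g-1$, so $\M_{g,1}$ has excess at most $g-1$.

For $n\geq2$, the forgetful map $\M_{g,n}\to\M_{g,1}$ is affine. By (A1), the same bound holds for $\M_{g,n}$.

Finally, let $P$ be a complex on $\M_g$, and let $\pi\colon\M_{g,1}\to\M_g$ be the universal curve. Multiplication by the Euler class of the fibres gives a map
\[
H^k(\M_g,P)\longrightarrow H^{k+2}(\M_{g,1},\pi^*P).
\]
It is injective, since its composition with integration over the fibre is multiplication by $2-2g$. The target vanishes when $k+2>(\amp P+1)+(g-1)$. Thus $\M_g$ has excess at most $g-2$.
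\end{proof}

Corollary~\ref{sub} follows by extending the local system by zero to $\M_g$.

\begin{proof}[Proof of Theorem~\ref{stable}]
Excess is subadditive under products. To see this, let $G$ be a complex on $M_1\times M_2$, where $M_1$ has excess $c_1$. If $U'$ is affine and \'etale over $M_2$, the projection $M_1\times U'\to M_1$ is affine. By (A1), $G$ has no cohomology on $M_1\times U'$ above degree $\amp G+c_1$. By (A2), the direct image of $G$ on $M_2$ has amplitude at most $\amp G+c_1$, and subadditivity follows.

Now stratify $U$ by dual graphs. The cohomology of $\mathcal F$ is built by long exact sequences from the groups $H^k(Z,i_Z^!\mathcal F)$, where $Z$ runs over the strata. Let the graph of $Z$ have $\epsilon$ edges and $\nu$ vertices, of which $m'\leq m$ have genus zero. By (A3),
\[
\amp i_Z^!\mathcal F\leq\dim\supp\mathcal F+\epsilon .
\]
The stratum $Z$ has a finite \'etale cover by a product of spaces $\M_{g_v,n_v}$, and the factors of genus zero are affine. By Theorem~\ref{main} and subadditivity, the excess of $Z$ is at most
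\[
\sum_{g_v>0}(g_v-1)=\bigl(g-(\epsilon-\nu+1)\bigr)-(\nu-m')=g-1+m'-\epsilon .
\]
Adding the two bounds proves the theorem.
\end{proof}

\section{Examples: level covers and special subvarieties}\label{examples}

The bounds of Theorem~\ref{main} are attained by local systems. Fullarton and Putman \cite{FulP} showed that level covers of $\M_g$ have nonzero rational cohomology in degree $4g-5$. For $n\geq1$, Brendle, Broaddus and Putman \cite{BBP} showed the same for level covers of $\M_{g,n}$ in degree $4g-4+n$. The direct image of the constant sheaf of such a cover has support of dimension $3g-3+n$, so it realises the bound. This completes the proof of Theorem~\ref{main}: the excess of $\M_g$ is exactly $g-2$, and that of $\M_{g,n}$ is exactly $g-1$ for $g,n\geq1$.

Corollary~\ref{sub} asks nothing about the singularities of the subvariety or its behaviour at infinity. For instance, when $2\leq k\leq(g+2)/2$, the curves of gonality at most $k$ form a closed subvariety of $\M_g$ of dimension $2g+2k-5$. This locus therefore has no rational cohomology above degree $3g+2k-7$. Likewise, no divisor in $\M_g$ has rational cohomology above degree $4g-6$, although its real dimension is $6g-8$.

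\end{document}
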